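\documentclass[a4paper,11pt]{scrartcl}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{prob}[theo]{Problem}
\newtheorem{exa}[theo]{Example}

\newcommand{\sym}{\operatorname{Sym}}
\newcommand{\alt}{\operatorname{Alt}}
\newcommand{\stab}{\operatorname{Stab}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\CA}{\mathcal A}
\newcommand{\CB}{\mathcal B}
\newcommand{\CO}{\mathcal O}
\newcommand{\CX}{\mathcal X}
\newcommand{\CY}{\mathcal Y}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\step}[1]{\par\smallskip\noindent(\textit{#1.})}
\newcommand{\algo}[1]{\underline{An algorithm for #1:}\par}
\newcommand{\case}[1]{\item[\normalfont\itshape If #1:]}
\newcommand{\inout}[2]{\leavevmode\\
\begin{tabular}{@{}p{0.11\linewidth}@{}p{0.88\linewidth}@{}}
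Input & #1\\ Output & #2\end{tabular}}

\begin{document}

\title{Computing Galois groups in simply exponential time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the Galois group of a polynomial of degree $n$ over a number
field can be computed deterministically in time $2^{\CO(n)}\ell^{\CO(1)}$,
where $\ell$ is the length of the input. The best previous bound, due to
Landau (1985), is polynomial in the order of the group and hence
$n^{\CO(n)}\ell^{\CO(1)}$ in the worst case.

We prove that every permutation group of degree $n$ acts on an explicit set of
$2^{\CO(n)}$ combinatorial objects in such a way that each proper subgroup has
more orbits. The Galois orbits on this set are found by factoring polynomials.
To get from orbits back to a group, we replace the objects by labeling cosets
and apply the canonization method of Schweitzer and Wiebking. We use neither
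the generalized Riemann hypothesis nor the classification of finite simple
groups.
\end{abstract}

\section{Introduction}

Computing the Galois group of a polynomial is one of the basic tasks of
algorithmic number theory. We are given a number field $K$ and a polynomial
$f\in K[x]$ of degree $n$, and we ask which permutations of the roots of $f$
extend to automorphisms of the splitting field over $K$. There can be $n!$ such
permutations. The answer is nevertheless short, because the group can be
described by polynomially many generators.

In practice the problem is solved with resolvents, following Stauduhar
\cite{Sta73} and Soicher and McKay \cite{SM85}. Modern versions, such as that
of Fieker and Kl\"uners \cite{FK14}, handle polynomials of large degree.
However, they do not come with a worst-case guarantee below factorial time.

The best known guarantee is due to Landau \cite{Lan85}. Her algorithm adjoins
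one root after the other, and it runs in time polynomial in the input length
$\ell$ and the order of the group. In the worst case this is
$n^{\CO(n)}\ell^{\CO(1)}$. Lenstra \cite[Section 3]{Len92} posed the problem of
finding a polynomial-time algorithm. Such algorithms are known for particular
questions about the group: whether it is solvable \cite{LM85}, whether it is
nilpotent \cite{AK12}, and whether it is the symmetric or the alternating group
\cite{Len92}. Under the generalized Riemann hypothesis, its order can be
computed with a $\#\mathrm{P}$ oracle \cite{AK03}. For the general problem,
however, we are not aware of any bound of the form
$2^{o(n\log n)}\ell^{\CO(1)}$. This remains so if we allow randomization,
assume the generalized Riemann hypothesis, and ask only for the order.

For several isomorphism problems, the step from $n!$ to $2^{\CO(n)}$ has been
made. Luks \cite{Luk99} made it for hypergraphs, Schweitzer and Wiebking
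\cite{SW19} for arbitrary combinatorial objects, and Wiebking \cite{Wie20} for
normalizers of permutation groups. In all these problems one can check directly
whether a given permutation belongs to the group that is sought. For a Galois
group even this is unclear, since the splitting field is too large to be
written down.

\paragraph*{Our Contribution}
We make the same step for Galois groups.

\begin{theo}\label{theo:main}
Let $K$ be a number field and let $f\in K[x]$ have degree $n$. Generators for
the Galois group of $f$ over $K$, as a permutation group on the complex roots
of $f$, can be computed deterministically in time $2^{\CO(n)}\ell^{\CO(1)}$,
where $\ell$ is the length of the encoding of $K$ and $f$.
\end{theo}

The polynomial need not be irreducible, and the degree of $K$ enters the bound
only polynomially. As consequences, we obtain simply exponential algorithms for
\begin{itemize}
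\item the degree of a splitting field, or of the field generated by any given
set of roots,
\item containment of two splitting fields, and the degree of their
intersection, and
\item the construction, for any $\Gamma\leq\sym(n)$, of an arithmetic circuit
for a polynomial whose stabilizer in $\sym(n)$ is exactly $\Gamma$.
\end{itemize}
We do not answer Lenstra's question. Whether polynomial time is possible remains
open.

\paragraph*{Our Technique}
We maintain a group $\Delta$ that is known to contain the Galois group $\Gamma$,
and we shrink it step by step. The outline of one step is classical
\cite{Sta73,SM85,FK14}. We let $\Delta$ act on a set of objects built from the
roots, and we find the orbits of $\Gamma$ on this set by factoring. If some
orbit of $\Gamma$ is not an orbit of $\Delta$, we replace $\Delta$ by the
stabilizer of that orbit. There are two obstacles to doing this in time
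$2^{\CO(n)}$.

First, we need a set of only $2^{\CO(n)}$ objects on which \emph{every} proper
subgroup of $\Delta$ has more orbits than $\Delta$. The regular action has this
property but is too large. The action on subsets is small enough but cannot
distinguish $\alt(n)$ from $\sym(n)$. We construct a subgroup $\Psi\leq\Delta$
of index $2^{\CO(n)}$ that is assembled from large alternating groups along a
tree. It is the stabilizer of a small object, and we show that no proper
subgroup of $\Psi$ has the same orbits as $\Psi$ on triples of subsets.
Combining that object with all such triples gives the required set
(Theorem~\ref{theo:complete}). This is the main new ingredient.

Second, we have to compute the stabilizer of a set of exponentially many nested
objects. Luks's algorithm \cite{Luk99} handles sets of subsets only. Babai's
algorithm \cite{Bab16}, applied to a domain of size $2^{\CO(n)}$, gives only the
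bound $2^{n^{\CO(1)}}$. Here we use the key idea of Schweitzer and Wiebking
\cite{SW19}. An object can be replaced by a labeling coset without changing any
symmetries, and the cosets can then be treated as objects in their own right.
Their algorithm for sets of cosets is exponential only in the size of the ground
set, which for us is $n$.

\paragraph*{Organization of the Paper}
Section~\ref{sec:tests} introduces the objects we use, called tests, and
computes their Galois orbits. Section~\ref{sec:replace} computes stabilizers of
sets of tests. Section~\ref{sec:reduce} constructs the subgroup $\Psi$, and
Section~\ref{sec:rigid} shows that its orbits distinguish it from its proper
subgroups. Section~\ref{sec:galois} combines these parts.

\section{Preliminaries}

\paragraph{Group Theory}
Throughout, $V$ is a set of size $n\geq 2$, and maps are composed from left to
right. If a group $\Delta$ acts on a set containing $X$, then $X^\Delta$ is the
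orbit of $X$ and $\stab_\Delta(X)$ is its stabilizer. We write
$\stab_\Delta(X,Y)$ for $\stab_\Delta(X)\cap\stab_\Delta(Y)$. For
$W\subseteq\Omega$, we regard $\alt(W)$ as a group on $\Omega$ that fixes all
points outside $W$. For $|W|\geq 7$ this group is simple, and every isomorphism
$\alt(W')\to\alt(W)$ is induced by a bijection $W'\to W$ \cite{DM96}. A
permutation group is \emph{primitive} if it is transitive and preserves no
partition other than the two trivial ones. We need one bound on such groups,
whose proof does not use the classification of finite simple groups.

\begin{theo}[Praeger and Saxl \cite{PS80}]\label{theo:ps}
A primitive group of degree $m$ that does not contain $\alt(m)$ has order less
than $4^m$.
\end{theo}

A subgroup $M\leq\Delta$ is \emph{subnormal} if there is a chain
$M=M_0\trianglelefteq M_1\trianglelefteq\dots\trianglelefteq M_d=\Delta$. This
property is preserved by homomorphic images and by intersecting with a subgroup
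of $\Delta$. A simple group has no subnormal subgroups other than itself and the
trivial group.

\paragraph{Algorithms for Permutation Groups}
Groups are represented by polynomially many generators, and cosets by a group
and a representative. We use the following facts \cite{Ser03}.
\begin{enumerate}
\item[(P1)] Orders, membership, orbits and pointwise stabilizers can be computed
in polynomial time. So can a nontrivial block system of a transitive group, if
there is one.
\item[(P2)] Suppose $\Delta\leq\sym(V)$ acts on objects for which images and
equality can be computed in time $n^{\CO(1)}$. Then the orbit $X^\Delta$, an
element of $\Delta$ mapping $X$ to each member of the orbit, and
$\stab_\Delta(X)$ can be computed in time $(n+|X^\Delta|)^{\CO(1)}$.
\end{enumerate}

\paragraph{Algorithms for Algebraic Numbers}
The field $K=\QQ(\theta)\subseteq\CC$ is given by the minimal polynomial of
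$\theta$ and a disc that isolates $\theta$. All polynomials are encoded densely,
so $n$ and $[K:\QQ]$ are at most $\ell$. We pass to the squarefree part of $f$
and multiply its roots by a suitable positive integer. This takes polynomial
time and does not change the permutation group. So we assume that the roots
$\alpha_v$, $v\in V$, are distinct algebraic integers. The Galois group
$\Gamma\leq\sym(V)$ acts by $\alpha_v\mapsto\alpha_{v^\gamma}$.
\begin{enumerate}
\item[(A1)] The roots can be isolated and approximated to $b$ bits in time
$(\ell+b)^{\CO(1)}$. All their conjugates over $\QQ$ have absolute value at most
$2^{\ell^{\CO(1)}}$.
\item[(A2)] Let $\beta$ be an algebraic integer of degree at most $d$ over $\QQ$
whose conjugates have absolute value at most $H\geq 2$. If $\beta\neq0$, then
its norm is a nonzero integer, so $|\beta|\geq H^{-d}$. Thus $\CO(d\log H)$ bits
of $\beta$ decide whether $\beta=0$.
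\item[(A3)] Given $d$, $H$ and $(d+\log H)^{\CO(1)}$ bits of such a $\beta$, its
minimal polynomial over $\QQ$ can be computed in polynomial time \cite{KLL88}.
Polynomials can be factored over $K$ in polynomial time \cite{Len83,Lan85}, and
(A2) tells us which monic factor vanishes at $\beta$. So the minimal polynomial
of $\beta$ over $K$ can be computed in time $(d+\log H+\ell)^{\CO(1)}$.
\end{enumerate}

\section{Tests and Their Galois Orbits}\label{sec:tests}

We work with the following objects over the ground set $V$.
\begin{itemize}
\item A \emph{list} is a tuple $(C_1,\ldots,C_m)$ of subsets of $V$, where
$1\leq m\leq n+3$.
\item An \emph{oriented list} $[C_1,\ldots,C_m]$ is a tuple of pairwise distinct
subsets of $V$, where $2\leq m\leq n$, considered up to even permutations of its
entries.
\item A \emph{constraint} is a set of at most $n$ lists and oriented lists.
\item A \emph{test} is a tuple of at most $3n+1$ constraints.
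\end{itemize}
The group $\sym(V)$ acts on all of these entry by entry. Tests have polynomial
size, and (P2) applies to them.

\begin{prob}\label{prob:orbits}
Compute Galois orbits of tests.
\inout{$K$, $f$, and a $\Gamma$-invariant set $J$ of tests.}
{The partition of $J$ into $\Gamma$-orbits.}
\end{prob}

\begin{lem}\label{lem:orbits}
Problem~\ref{prob:orbits} can be solved in time $(|J|+\ell)^{\CO(1)}$.
\end{lem}

We first encode tests as polynomials, using the products and Vandermonde
determinants familiar from the resolvent method. Take variables $x_v$ for
$v\in V$ and $t_1,\ldots,t_4$. For a subset $C$, a constraint $D$ and a test
$(D_1,\ldots,D_r)$, define
\begin{align*}
p(C)&:=\prod_{v\in C}(t_1-x_v),\\
p((C_1,\ldots,C_m))&:=\sum_{i=1}^m p(C_i)\,t_2^i,\\
p([C_1,\ldots,C_m])&:=\prod_{i=1}^m\bigl(t_2-p(C_i)\bigr)
 +t_2^{m+1}\prod_{i<j}\bigl(p(C_i)-p(C_j)\bigr),\\
p(D)&:=\prod_{L\in D}\bigl(t_3-p(L)\bigr),\\
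p((D_1,\ldots,D_r))&:=\sum_{j=1}^r p(D_j)\,t_4^j.
\end{align*}
The third expression is unchanged by even permutations of the $C_i$, so it is
well defined. For a test $\CX$, the polynomial $p(\CX)$ has integer
coefficients, degree $n^{\CO(1)}$, and an arithmetic circuit of size
$n^{\CO(1)}$. Renaming each $x_v$ to $x_{v^\sigma}$ turns $p(\CX)$ into
$p(\CX^\sigma)$.

\begin{lem}\label{lem:injective}
Distinct tests have distinct polynomials. This remains true after substituting
pairwise distinct complex numbers for the variables $x_v$.
\end{lem}

\begin{proof}
It suffices to prove the second statement. The nonzero polynomial $p(C)$
determines $C$ by its roots. As polynomials in $t_2$, lists have constant term
zero and oriented lists do not. A list is determined by the coefficients. For an
oriented list, the Vandermonde product is nonzero. So the degree in $t_2$
determines $m$, and the terms of degree at most $m$ determine the set
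$\{C_1,\ldots,C_m\}$ by unique factorization. The leading coefficient then
determines the orientation, because it changes sign under odd permutations.
Finally, $p(D)$ is nonzero and determines $D$ by unique factorization, and a
test is determined by the coefficients of the powers of $t_4$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:orbits}]
Let $N:=|J|$, and let $e=n^{\CO(1)}$ exceed the degree of every $p(\CX)$. Let
$q_\CX\in\CC[t]$ be obtained from $p(\CX)$ by substituting $\alpha_v$ for $x_v$
and $t^{e^{i-1}}$ for $t_i$.

\smallskip\noindent\algo{Problem~\ref{prob:orbits}}
\begin{quote}
Find an integer $1\leq s\leq N^2e^4$ for which the numbers
$\beta_\CX:=q_\CX(s)$, $\CX\in J$, are pairwise distinct.\\
Compute the minimal polynomial of each $\beta_\CX$ over $K$.\\
Return the partition of $J$ according to these minimal polynomials.
\end{quote}

\step{Correctness} The substitution for the $t_i$ is injective on monomials of
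degree less than $e$. By Lemma~\ref{lem:injective}, the $q_\CX$ are therefore
pairwise distinct. They have degree less than $e^4$, so a suitable $s$ exists.
An element $\gamma\in\Gamma$ maps $\beta_\CX$ to $\beta_{\CX^\gamma}$. Hence two
tests lie in the same $\Gamma$-orbit if and only if their numbers are conjugate
over $K$.

\step{Running time} For every candidate $s$, the numbers $q_\CX(s)$ are
algebraic integers that are permuted by $\Gamma$. So each has degree at most
$N\ell$ over $\QQ$, and each difference of two has degree at most $N^2\ell$. By
(A1), their conjugates have absolute value at most $2^{(\ell+\log N)^{\CO(1)}}$,
and they can be approximated to $b$ bits in time $(\ell+\log N+b)^{\CO(1)}$. We
can thus check each candidate by (A2) and compute the minimal polynomials by
(A3), within the stated bound.
\end{proof}

This lemma is the only place where we compute with algebraic numbers.

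\section{Replacing Tests by Labeling Cosets}\label{sec:replace}

We recall the notions of \cite{SW19} that we need. A \emph{labeling} of $V$ is a
bijection $\rho:V\to\{1,\ldots,n\}$. A \emph{labeling coset} is a set
$\Lambda=\Theta\rho$ with $\Theta\leq\sym(V)$. A permutation $\sigma$ acts on
labeling cosets by $\Lambda^\sigma:=\sigma^{-1}\Lambda$.

\begin{theo}[Schweitzer and Wiebking {\cite[Section 7]{SW19}}]\label{theo:sw}
Given a set $\mathcal L$ of labeling cosets of $V$ and a labeling coset
$\Delta\rho$, the group
$\{\sigma\in\Delta\mid\mathcal L^\sigma=\mathcal L\}$ can be computed
deterministically in time $2^{\CO(n)}(1+|\mathcal L|)^{\CO(1)}$.
\end{theo}

Their algorithm returns a canonical labeling coset of this group, from which we
read off the group.

\begin{prob}\label{prob:stab}
Compute the stabilizer of a set of tests.
\inout{A group $\Delta\leq\sym(V)$, a test $\CX$, and a set
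$O\subseteq\CX^\Delta$.}
{The group $\stab_\Delta(O)$.}
\end{prob}

\begin{lem}\label{lem:stab}
Problem~\ref{prob:stab} can be solved in time $2^{\CO(n)}|\CX^\Delta|^{\CO(1)}$.
\end{lem}

\begin{proof}
We follow the object replacement of \cite[Section 5]{SW19}. Fix a labeling
$\rho$. For $\CY\in\CX^\Delta$ let
\[
\Lambda(\CY):=\{\delta\rho\mid\delta\in\Delta,\ \CY^\delta=\CX\}.
\]
This is a labeling coset of the group $\stab_\Delta(\CY)$, and it can be
computed by (P2). Different tests $\CY$ give disjoint cosets, and
$\sigma^{-1}\Lambda(\CY)=\Lambda(\CY^\sigma)$ for all $\sigma\in\Delta$. Hence
$\sigma\in\Delta$ preserves $O$ if and only if it preserves
$\mathcal L:=\{\Lambda(\CY)\mid\CY\in O\}$. We apply Theorem~\ref{theo:sw} to
$\mathcal L$ and $\Delta\rho$.
\end{proof}

\section{Construction of Locally Alternating Subgroups}\label{sec:reduce}

\paragraph{Trees and Local Groups}
A \emph{tree} on $V$ is a family $\CB$ of nonempty subsets of $V$, called
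\emph{nodes}, such that $V$ and all singletons are nodes and any two nodes are
disjoint or nested. A node $B$ is \emph{inner} if $|B|\geq2$. Its
\emph{children} are the maximal nodes properly contained in it. They form a
partition $\ch(B)$ of $B$ into at least two parts. Since there are $n$ leaves,
\begin{equation}\label{eq:children}
\sum_{B\text{ inner}}\bigl(|\ch(B)|-1\bigr)=n-1 .
\end{equation}
In particular, there are at most $n-1$ inner nodes.

Suppose that $\Psi\leq\sym(V)$ preserves $\CB$. An element of $\Psi$ that fixes
a node also fixes all nodes containing it. The \emph{local group} of $\Psi$ at
an inner node $B$ is the group induced by $\stab_\Psi(B)$ on $\ch(B)$. We call
$B$ \emph{good} if the local group is trivial, or if $|\ch(B)|\geq50$ and the
local group is $\alt(\ch(B))$. The group $\Psi$ is \emph{locally alternating on
$\CB$} if it preserves $\CB$ and all inner nodes are good.

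\begin{prob}\label{prob:reduce}
Compute a locally alternating subgroup of small index.
\inout{A group $\Delta\leq\sym(V)$.}
{A test $\CX$ with at most $3n$ constraints and a tree $\CB$ such that
$|\CX^\Delta|\leq200^n$ and $\stab_\Delta(\CX)$ is locally alternating on
$\CB$.}
\end{prob}

\begin{lem}\label{lem:reduce}
Every instance of Problem~\ref{prob:reduce} has a solution, and one can be
computed in time $2^{\CO(n)}$.
\end{lem}

\paragraph{Intuition for the Construction}
By \eqref{eq:children}, we can afford a constant factor in the index for every
child of every node. By Theorem~\ref{theo:ps}, this pays for making a primitive
local group trivial, unless it is a large alternating or symmetric group. A
symmetric group is cut down to the alternating group by choosing an orientation.
Passing to a subgroup may spoil nodes that were good before, so we repeat these
steps and refine the tree as we go. Trees of blocks are a standard tool since
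\cite{Luk82}, and the accounting resembles that of \cite{BCP82}.

\begin{proof}[Proof of Lemma~\ref{lem:reduce}]
\algo{Problem~\ref{prob:reduce}}
\noindent Let $\Psi:=\Delta$, let $\CX$ be the empty test, and let $\CB$ consist
of $V$ and the singletons. As long as some inner node $B$ is not good for
$\Psi$, do the following.

Let $\ch(B)=\{C_1,\ldots,C_m\}$ and let $P$ be the local group at $B$. For each
$B'\in B^\Psi$ choose $\psi_{B'}\in\Psi$ mapping $B$ to $B'$.
\begin{description}
\case{$P$ is not primitive} (\emph{Subdivide} the nodes in $B^\Psi$.)\\
Choose a nontrivial $P$-invariant partition of $\ch(B)$.\\
\emph{(Since $P\neq1$, the orbits or a block system give one.)}\\
For each class with at least two members, add the union of its members and all
$\Psi$-images of this union to $\CB$.
\case{$P$ is primitive, and $m<50$ or $\alt(\ch(B))\not\leq P$}
(\emph{Freeze} the nodes in $B^\Psi$.)\\
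Let $D:=\{(C_1,\ldots,C_m)^{\psi_{B'}}\mid B'\in B^\Psi\}$.\\
Append $D$ to $\CX$ and replace $\Psi$ by $\stab_\Psi(D)$.
\case{$m\geq50$ and $P=\sym(\ch(B))$} (\emph{Orient} the nodes in $B^\Psi$.)\\
Let $D:=\{[C_1,\ldots,C_m]^{\psi_{B'}}\mid B'\in B^\Psi\}$.\\
Append $D$ to $\CX$ and replace $\Psi$ by $\stab_\Psi(D)$.
\end{description}
When all inner nodes are good, return $\CX$ and $\CB$.

\step{Correctness} The three cases cover all nodes that are not good. We claim
that at all times $\Psi=\stab_\Delta(\CX)$ and $\CB$ is a $\Psi$-invariant tree.
Only subdivision needs an argument. The nodes in $B^\Psi$ have equal size and
are thus pairwise disjoint. Since the chosen partition is $P$-invariant, the new
nodes inside each $B'\in B^\Psi$ are disjoint unions of children of $B'$ and are
pairwise disjoint. So $\CB$ remains a tree. Each subdivided node receives at
least one new node as a child, and the children of all other old nodes stay the
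same.

A constraint $D$ contains exactly one member for each $B'\in B^\Psi$, and the
entries of this member are the children of $B'$. So an element that fixes both
$D$ and $B'$ fixes this member. It follows that a frozen node has a trivial
local group from then on, and it is never treated again. Likewise, the local
group of an oriented node consists of even permutations until the node is
subdivided.

There are at most $n-1$ inner nodes in the end. Counted with multiplicity over
all nodes, there are therefore fewer than $n$ subdivisions, fewer than $n$
freezings, and fewer than $2n$ orientations. So the algorithm stops after fewer
than $4n$ rounds, and $\CX$ has at most $3n$ constraints.

\step{Index} In a round that appends $D$, the order of $\Psi$ drops by the
factor $|D^\Psi|$. Every member of $D^\Psi$ again consists of one list, or one
oriented list, for each $B'\in B^\Psi$.

When we freeze, this list lies in the $\Psi$-orbit of $(C_1,\ldots,C_m)$, which
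leaves $|P|$ possibilities for each $B'$. If $m<50$, then
$|P|\leq m!\leq50^{m-1}$. Otherwise $|P|<4^m\leq50^{m-1}$ by
Theorem~\ref{theo:ps}. A node is frozen at most once and keeps its children
afterwards. By \eqref{eq:children} for the final tree, all freezings together
contribute a factor of at most $50^{n-1}$.

When we orient, there are two possibilities for each $B'$. So all orientations
together contribute a factor of at most $2^{2n}$. Hence
$|\CX^\Delta|=[\Delta:\Psi]\leq200^n$.

\step{Running time} Orbits of nodes have size at most $n$, so local groups can
be computed and analyzed in polynomial time by (P1) and (P2). Each orbit
$D^\Psi$ has size at most $200^n$, so $\stab_\Psi(D)$ can be computed in time
$2^{\CO(n)}$ by (P2).
\end{proof}

\section{Orbits of Locally Alternating Groups}\label{sec:rigid}

The goal of this section is the following lemma.

\begin{lem}\label{lem:rigid}
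Let $\Psi$ be locally alternating on a tree $\CB$. If $\Theta\leq\Psi$ has the
same orbits as $\Psi$ on ordered triples of subsets of $V$, then $\Theta=\Psi$.
\end{lem}

\paragraph{Intuition for the Proof}
It is not hard to see that $\Theta$ has the same local groups as $\Psi$. This
does not yet determine its order, because the actions at different nodes may
depend on each other, even if the nodes lie on different levels.

\begin{exa}
Let $m\geq51$ and let $\alt(m)$ act on the pairs $(a,b)$ of distinct elements of
$\{1,\ldots,m\}$. Group the pairs by their first entry. The local group at the
root is $\alt(m)$, and at each of its $m$ children it is $\alt(m-1)$. But the
action on the children of the root already determines the whole permutation.
\end{exa}

We show that every such dependency is visible on a \emph{pair} of nodes. For
nodes on one level, this is essentially Scott's lemma on subdirect products of
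simple groups \cite{Sco80}. Across levels, the statement is close in spirit to
Babai's lemma on unaffected stabilizers \cite{Bab16}. That lemma requires the
degree of the alternating group to exceed the logarithm of the orbit length. We
cannot guarantee this, and we argue directly.

\paragraph{Stabilizers of Nodes}
Call a permutation group on a set $\Omega$ \emph{tame} if it has order at most
$360$ or equals $\alt(W)$ for some $W\subseteq\Omega$ with $|W|\geq7$. Since
$|\alt(6)|=360$, a point stabilizer in a tame group is tame.

\begin{lem}\label{lem:link}
Let a group $A$ act on $\Omega$ and on $\Omega'$. Suppose it induces $\alt(W)$
with $|W|\geq7$ on $\Omega$ and a tame group on $\Omega'$. Suppose also that the
kernel of the action on $\Omega'$ acts trivially on $\Omega$. Then $A$ induces
$\alt(W')$ on $\Omega'$ for some $W'$, and there is a bijection $W'\to W$ that
commutes with the action of $A$.
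\end{lem}

\begin{proof}
The group induced on $\Omega'$ has $\alt(W)$ as a quotient, so its order exceeds
$360$. It is therefore a simple group $\alt(W')$. The quotient map is then an
isomorphism, and it is induced by a bijection.
\end{proof}

\begin{lem}\label{lem:tame}
Let $\Psi$ be locally alternating on $\CB$, let $\CA\subseteq\CB$, and let
$U\in\CA$ be an inner node. Then the subgroup of $\Psi$ that fixes every node in
$\CA$ induces a tame group on $\ch(U)$.
\end{lem}

\begin{proof}
We may assume that with every node, $\CA$ contains all nodes above it. We use
induction on $|\CA|$, for all $U$ at once. If every node in $\CA$ contains $U$,
then the subgroup is $\stab_\Psi(U)$, and the local group at $U$ is tame.

Otherwise let $C$ be minimal among the nodes in $\CA$ that do not contain $U$,
and let $B$ be the parent of $C$. No node in $\CA$ is properly contained in $C$.
So the induction hypothesis applies to $\CA\setminus\{C\}$, which contains $U$
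and $B$. The subgroup $A$ fixing all nodes in $\CA\setminus\{C\}$ thus induces
tame groups on $\ch(U)$ and on $\ch(B)$. We have to show that $\stab_A(C)$
induces a tame group on $\ch(U)$.

This is clear if $A$ induces a group of order at most $360$ on $\ch(U)$. So
assume that it induces $\alt(W)$ with $|W|\geq7$. The kernel of $A$ on $\ch(B)$
is contained in $\stab_A(C)$, and it induces a normal subgroup of $\alt(W)$. If
this is all of $\alt(W)$, we are done. If it is trivial, then
Lemma~\ref{lem:link} shows that $\stab_A(C)$ induces either $\alt(W)$ or a point
stabilizer of $\alt(W)$. Both are tame.
\end{proof}

\paragraph{A Formula for the Order}
Fix an ordering $U_1,\ldots,U_q$ of the inner nodes of $\CB$ in which every node
comes after its parent. Call a node $C$ \emph{known before $U_i$} if $C=V$ or
$C$ is a child of some $U_h$ with $h<i$. Call $U_i$ \emph{free} for $\Psi$ if,
for every node $C$ known before $U_i$, the pairs $(C,C')$ with $C'\in\ch(U_i)$
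all lie in one $\Psi$-orbit. An element that maps one child of $U_i$ to another
fixes $U_i$. So the condition for $C$ says that $\stab_\Psi(U_i,C)$ is
transitive on $\ch(U_i)$.

\begin{lem}\label{lem:order}
If $\Psi$ is locally alternating on $\CB$, then
\[
|\Psi|=\prod_{U_i\text{ free for }\Psi}\tfrac12\,|\ch(U_i)|!\;.
\]
\end{lem}

\begin{proof}
Let $M_1:=\Psi$, and let $M_{i+1}$ be the subgroup of $M_i$ that fixes every
child of $U_i$. Then $M_i$ fixes all nodes known before $U_i$, including $U_i$
itself. Hence $M_{i+1}$ is normal in $M_i$, and $M_i/M_{i+1}$ is the group
induced by $M_i$ on $\ch(U_i)$. Moreover $M_{q+1}=1$.

The group $M_i$ is subnormal in $\Psi$, and so in $\stab_\Psi(U_i)$. It thus
induces a subnormal subgroup of the local group at $U_i$. So either $M_i$ acts
trivially on $\ch(U_i)$, or $|\ch(U_i)|\geq50$ and $M_i$ induces
$\alt(\ch(U_i))$. In the second case $U_i$ is free, because $M_i$ is transitive
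on $\ch(U_i)$ and fixes all nodes known before $U_i$. It remains to show that
$U:=U_i$ is not free in the first case.

If the local group at $U$ is trivial, the condition fails for $C=V$. So assume
that the local group is $S:=\alt(\ch(U))$ with $|\ch(U)|\geq50$. Let
$\varphi:\stab_\Psi(U)\to S$ be the action on the children, and let
$L_h:=M_h\cap\stab_\Psi(U)$. Each $\varphi(L_h)$ is subnormal in $S$ and thus
equals $S$ or $1$. We have $\varphi(L_1)=S$ and $\varphi(L_i)=\varphi(M_i)=1$.
So there is an $h<i$ with
\[
\varphi(L_h)=S\qquad\text{and}\qquad\varphi(L_{h+1})=1 .
\]
Let $B:=U_h$ and $A:=\stab_\Psi(U,B)$, and let $N$ be the kernel of $A$ on
$\ch(B)$. Since $M_h$ fixes $B$, we have $L_h=M_h\cap A$. So $L_h$ is subnormal
in $A$, and $\varphi(A)=S$. Furthermore $N\cap L_h=L_{h+1}$.

We claim that $\varphi(N)=1$. Otherwise $\varphi(N)=S$, as $N$ is normal in $A$.
Take a chain $A=A_0\trianglerighteq A_1\trianglerighteq\dots\trianglerighteq
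A_d=L_h$, and define commutator subgroups by $N_0:=N$ and $N_{j+1}:=[N_j,L_h]$.
By induction on $j$ we have $N_j\leq N\cap A_j$, because
$[A_j,A_{j+1}]\leq A_{j+1}$. Also by induction, $\varphi(N_j)=S$, because
$[S,S]=S$. For $j=d$ this gives $\varphi(L_{h+1})=S$, a contradiction.

By Lemma~\ref{lem:tame}, the group $A$ induces a tame group on $\ch(B)$. By the
claim, Lemma~\ref{lem:link} applies with $\Omega=\ch(U)$ and $\Omega'=\ch(B)$.
So there is a child $C$ of $B$ such that $\stab_A(C)$ fixes a child of $U$. The
node $C$ is known before $U$, and $\stab_A(C)=\stab_\Psi(U,C)$. Hence $U$ is not
free.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:rigid}]
We first show that $\Theta$ is locally alternating on $\CB$. Where the local
group of $\Psi$ is trivial, so is that of $\Theta$. So let $B$ be a node with
$m\geq50$ children at which $\Psi$ has local group $\alt(\ch(B))$. Let
$P\leq\alt(\ch(B))$ be the local group of $\Theta$ at $B$.

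A coloring of $\ch(B)$ with the eight colors $\{0,1\}^3$ corresponds to a triple
$(S_1,S_2,S_3)$, where $S_j$ is the union of the children whose $j$-th bit is
$1$. Take two distinct colorings in the same orbit of $\alt(\ch(B))$. Their
triples lie in one $\Psi$-orbit, so some $\theta\in\Theta$ maps one to the
other. Not all $S_j$ are empty, so $B^\theta$ meets $B$, and therefore
$B^\theta=B$. This shows that $P$ has the same orbits on colorings as
$\alt(\ch(B))$.

Since $m>8$, every coloring has a class with at least two members. So these
orbits are determined by the sizes of the color classes. In particular $P$ is
doubly transitive, and hence primitive. There are at most $(m+1)^8$ orbits on
the $8^m$ colorings, so
\[
|P|\geq\frac{8^m}{(m+1)^8}>4^m ,
\]
where we use that $2^m>(m+1)^8$ for $m\geq50$. By Theorem~\ref{theo:ps},
$P=\alt(\ch(B))$.

Thus both groups are locally alternating on $\CB$. They have the same orbits on
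pairs of nodes, so the same nodes are free for them. By Lemma~\ref{lem:order},
$|\Theta|=|\Psi|$.
\end{proof}

\section{Computation of Galois Groups}\label{sec:galois}

We can now define a set of tests that detects all proper subgroups of a given
group $\Delta\leq\sym(V)$. Let $\CX$ be the test computed for $\Delta$ in
Lemma~\ref{lem:reduce}. For a test $\CY\in\CX^\Delta$ and a triple $T$ of subsets
of $V$, let $\CY*T$ be the test obtained by appending the constraint $\{T\}$ to
$\CY$. Define
\[
J(\Delta):=\{\CY*T\mid\CY\in\CX^\Delta,\ T\text{ a triple of subsets of }V\}.
\]
This set is $\Delta$-invariant, has at most $200^n\cdot8^n$ elements, and can be
computed in time $2^{\CO(n)}$.

\begin{theo}\label{theo:complete}
If $\Gamma\leq\Delta$ has the same orbits on $J(\Delta)$ as $\Delta$, then
$\Gamma=\Delta$.
\end{theo}

\begin{proof}
Let $\Psi:=\stab_\Delta(\CX)$. The tests $\CY*(\emptyset,\emptyset,\emptyset)$
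form one $\Delta$-orbit, so $\Gamma$ is transitive on $\CX^\Delta$.

Let $T$ and $T'$ be triples in the same $\Psi$-orbit. Then $\CX*T$ and $\CX*T'$
lie in one $\Delta$-orbit, so some $\gamma\in\Gamma$ maps the first to the
second. This element fixes $\CX$, and so it lies in $\Gamma\cap\Psi$. Hence
$\Gamma\cap\Psi$ has the same orbits on triples as $\Psi$. By
Lemma~\ref{lem:rigid}, $\Gamma\cap\Psi=\Psi$. It follows that
$|\Gamma|=|\CX^\Delta|\cdot|\Psi|=|\Delta|$.
\end{proof}

\paragraph{Comparison to Previous Algorithms}
Stauduhar's method tries the maximal subgroups of $\Delta$ one by one, using
resolvents whose degree is the index of the subgroup. This index can be
$n^{\Omega(n)}$, as it is for the diagonal subgroup of
$\alt(n/2)\times\alt(n/2)$. In practice one avoids such steps with resolvents of
smaller degree, provided they happen to factor \cite{SM85,FK14}.
Theorem~\ref{theo:complete} says that an explicit supply of resolvents of degree
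$2^{\CO(n)}$ always suffices. Lemma~\ref{lem:stab} turns a factorization into a
smaller group, so we never need to list maximal subgroups.

\begin{proof}[Proof of Theorem~\ref{theo:main}]
\algo{the Galois group of $f$}
\noindent Let $\Delta:=\sym(V)$ and repeat the following.

Compute $J(\Delta)$ and its partition into $\Delta$-orbits. Compute its
partition into $\Gamma$-orbits using Lemma~\ref{lem:orbits}.
\begin{description}
\case{the two partitions are equal} Return $\Delta$.
\case{some $\Gamma$-orbit $O$ is not a $\Delta$-orbit}
Replace $\Delta$ by $\stab_\Delta(O)$ using Lemma~\ref{lem:stab}.
\end{description}

\step{Correctness} We have $\Gamma\leq\Delta$ at the start, and this is
maintained because $\Gamma$ preserves $O$. In particular $J(\Delta)$ is
$\Gamma$-invariant, as Lemma~\ref{lem:orbits} requires, and $O$ lies inside one
$\Delta$-orbit, as Lemma~\ref{lem:stab} requires. When the algorithm returns,
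$\Delta=\Gamma$ by Theorem~\ref{theo:complete}.

\step{Running time} The set $O$ is a nonempty proper subset of a $\Delta$-orbit,
so its stabilizer is a proper subgroup of $\Delta$. There are thus at most
$1+\log_2 n!$ rounds. Since $|J(\Delta)|\leq1600^n$, each round takes time
$2^{\CO(n)}\ell^{\CO(1)}$ by Lemmas~\ref{lem:orbits}, \ref{lem:stab}
and~\ref{lem:reduce}.
\end{proof}

\paragraph{Splitting Fields and Invariants}
Once the group is known, questions about the splitting field can be answered
without constructing the field.

\begin{cor}
Let $f,g\in K[x]$ have degrees summing to $n$, and let $F$ and $G$ be their
splitting fields. In time $2^{\CO(n)}\ell^{\CO(1)}$ we can compute the degree
over $K$ of the field generated by any given set of roots, decide whether
$F\subseteq G$, and compute $[F\cap G:K]$.
\end{cor}

\begin{proof}
Compute the Galois group $\Gamma$ of $fg$. The degree of the field generated by
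a set of roots is the index of the pointwise stabilizer of this set. Let
$\Gamma_f$ and $\Gamma_g$ be the pointwise stabilizers of the roots of $f$ and
of $g$. Then $F\subseteq G$ if and only if $\Gamma_g\leq\Gamma_f$, and
$[F\cap G:K]=[\Gamma:\langle\Gamma_f,\Gamma_g\rangle]$. All of this can be
computed by (P1).
\end{proof}

The resolvent method also needs polynomials with a prescribed stabilizer. The
generic construction is an orbit sum with $|\Gamma|$ terms. Our descent gives a
simply exponential circuit for every group.

\begin{cor}
Given $\Gamma\leq\sym(V)$, we can compute in time $2^{\CO(n)}$ an arithmetic
circuit for an integer polynomial in the variables $x_v$, $v\in V$, and six
auxiliary variables, whose stabilizer under permutations of the $x_v$ is exactly
$\Gamma$.
\end{cor}

\begin{proof}
Run the algorithm of Theorem~\ref{theo:main}, computing the $\Gamma$-orbits by
(P2) instead of Lemma~\ref{lem:orbits}. Let $O_1,\ldots,O_r$ be the orbits it
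chooses. Then $\Gamma$ is the intersection of their stabilizers in $\sym(V)$.
Consider
\[
\sum_{j=1}^r t_6^{\,j}\prod_{\CY\in O_j}\bigl(t_5-p(\CY)\bigr).
\]
By Lemma~\ref{lem:injective} and unique factorization, a permutation fixes this
polynomial if and only if it preserves every $O_j$. The circuit has size
$2^{\CO(n)}$.
\end{proof}

\section{Outlook and Open Questions}

We have shown that Galois groups can be computed in simply exponential time. The
algorithm accesses the polynomial only by asking for the orbits on a set of
tests. It therefore carries over to any setting in which an unknown permutation
group is accessible through such queries. We made no attempt to optimize the
base of the exponential.

The main open problem is still whether Galois groups can be computed in
polynomial time. A more modest goal is time $2^{o(n)}\ell^{\CO(1)}$. Our tests
cannot reach it as they stand. A solvable group has no nontrivial locally
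alternating subgroup, so for a group such as $\sym(2)^{n/2}$ the orbit
$\CX^\Delta$ is already exponentially large. A natural first case is a product
of many polynomials of bounded degree.

Finally, our algorithm stores exponentially many tests. We ask whether the same
running time is possible in polynomial space.

\end{document}
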